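\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\G}{\Gamma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\begin{document}

\title{A finiteness theorem for all hyperbolic reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every reflection group of finite covolume in hyperbolic space of dimension at least four contains a conjugate of one of finitely many Zariski dense groups. We deduce that the quasi-arithmetic reflection groups in these dimensions are defined by finitely many quadratic forms, and that the number of all reflection groups grows at most exponentially with the covolume.
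\end{abstract}

\maketitle

\section{Introduction}

A Coxeter polyhedron is a convex polyhedron $P\subset\HH^n$ whose dihedral angles are submultiples of $\pi$. In this paper $P$ always has finitely many facets and finite volume, and a reflection group is the lattice $\G<\Isom(\HH^n)$ generated by the reflections in the facets of such a $P$. Following Vinberg \cite{Vinberg67}, $\G$ is quasi-arithmetic if it is conjugate into $\mathrm{O}(f,k)$, where $k$ is a totally real number field and $f$ is a quadratic form over $k$ of signature $(n,1)$ whose other Galois conjugates are definite. It is arithmetic if, in addition, it is commensurable with the group of integral points. Agol, Belolipetsky, Storm and Whyte \cite{ABSW} and Nikulin \cite{Nikulin07} showed that the maximal arithmetic reflection groups are finite in number, up to conjugacy. Nothing of this kind can hold word for word for non-arithmetic groups, since there are infinitely many commensurability classes of reflection groups even in dimensions $4$ and $5$ \cite{BDR}.

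Our main result is a finiteness theorem which applies to every reflection group in dimension $n\ge4$, arithmetic or not. Given $\epsilon>0$, there is a finite list of $(n-1)$-dimensional polyhedra such that, in any Coxeter polyhedron in $\HH^n$, all but a proportion $\epsilon$ of the facets are congruent to members of the list. The walls around these facets are also arranged in one of finitely many ways. As a result, every reflection group contains a conjugate of one of finitely many Zariski dense subgroups of $\Isom(\HH^n)$ (Theorem \ref{main}). By the theorem of Prokhorov and Khovanskii \cite{Prokhorov86, Khovanskii86}, Coxeter polyhedra exist only for $n\le995$ (this bound was recently lowered to $81$ in \cite{GuoZheng} and to $57$ in \cite{Kolpakov}), so one finite list serves for all $n\ge4$. The restriction on $n$ is necessary. In the right-angled L\"obell polyhedron $L_m\subset\HH^3$, every facet has a side in common with a regular right-angled $m$-gon, and the length of that side determines $m$.

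We give three applications. The first is that only finitely many fields $k$, and finitely many forms $f$ up to similarity, define quasi-arithmetic reflection groups in dimensions $n\ge4$ (Corollary \ref{forms}). Dotti and Kolpakov \cite{DottiKolpakov} proved that the number of fields is finite for $n\ge14$, using an approach of Vinberg, and that it is infinite for $n=2$. The second is the theorem of \cite{ABSW, Nikulin07} for $n\ge4$, which now follows by linear algebra (Corollary \ref{arithmetic}). The third is that for $n\ge4$ there are at most $C^V$ conjugacy classes of reflection groups of covolume at most $V$ (Theorem \ref{growth}). This matches the exponential lower bound obtained by Allcock \cite{Allcock06} for $n\le19$, $n\ne16,17$. The corresponding number of torsion-free lattices grows like $V^{cV}$ \cite{BGLM}.

The earlier proofs of arithmetic finiteness all depend on integrality. Nikulin's work for $n\ge10$ \cite{Nikulin80, Nikulin81} finds a narrow part of the polyhedron and estimates the algebraic integers in its Gram matrix. The arguments of Long--Maclachlan--Reid \cite{LMR06}, Agol \cite{Agol06} and \cite{ABSW} use the spectral gap of congruence groups, and the proof in \cite{Nikulin07} relies on the first two of these. The later proofs of Fisher--Hurtado \cite{FisherHurtado} and Raimbault \cite{Raimbault} use the arithmetic Margulis lemma. We use Andreev's rigidity theorem \cite{Andreev} in place of integrality: a facet of dimension at least three is determined by its combinatorial type and its angles. It then remains to show that most facets have bounded combinatorics and no small angles. For the combinatorics, the inequality of Nikulin and Khovanskii \cite{Nikulin81, Khovanskii86} controls only faces of dimension at most $n/2$. We control the facets by looking at the wall farthest from an interior point. This device is Nikulin's \cite{Nikulin80}, and the count it leads to is a familiar one for systems of balls \cite{MTTV}. For the angles, we show that a ridge with a small dihedral angle is surrounded by a large volume.

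{\bf Remark:} We do not prove that a Coxeter polyhedron is assembled entirely from finitely many types of pieces, or that the non-arithmetic reflection groups have finitely many fields of definition. These questions, and the quasi-arithmetic case in dimension $3$, are discussed in the last section.

\section{Acute-angled polyhedra}

In this section, we fix notation and recall the rigidity theorem. Let $\RR^{n,1}$ carry a form $\ip{\cdot}{\cdot}$ of signature $(n,1)$, and let $\HH^n$ be one sheet of the hyperboloid $\ip xx=-1$. We write a polyhedron of finite volume as
$$P=\{x\in\HH^n \mid \ip xs\le0 \text{ for all } s\in S\},$$
where $S$ is the set of outward unit normals to its facets. The facet with normal $s$ is $F_s$, and we put $N=|S|$. For $x\in P$, the number $-\ip xs$ is the hyperbolic sine of the distance from $x$ to the wall $s^\perp$. In the Klein model, the closure of $P$ is a compact convex polytope, and its ideal vertices are counted as faces.

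A {\it ridge} is a face of codimension two. Two normals are {\it adjacent} if their facets meet in a ridge, and a {\it clique} is a nonempty set of pairwise adjacent normals. The {\it star} $\St(s)$ consists of $s$ and the normals adjacent to it. A set of vectors is {\it irreducible} if it spans $\RR^{n,1}$ and is not a union of two nonempty mutually orthogonal subsets.

Assume now that $P$ is acute-angled, that is, none of its dihedral angles exceeds $\pi/2$. The following facts are standard; see \cite{Vinberg85}.

{\bf Fact 1:} If $s,t$ are adjacent with dihedral angle $\theta$, then $\ip st=-\cos\theta$. If they are distinct and not adjacent, then $\ip st\le-1$. In particular, in a Coxeter polyhedron the product of two distinct normals is either $0$ or at most $-\frac12$.

{\bf Fact 2:} Let $Q$ be a face of codimension $j$ which is not an ideal vertex, and let $J(Q)$ be the set of normals of the facets containing $Q$. Then $J(Q)$ has $j$ elements, they are pairwise adjacent, and their Gram matrix is positive definite. Every subset of $J(Q)$ is equal to $J(Q')$ for a face $Q'\supset Q$. If $\dim Q\ge2$, then $Q$ is an acute-angled polyhedron of finite volume. Each facet of $Q$ is $Q\cap F_u$ for a unique $u\notin J(Q)$, and its normal is a positive multiple of the projection of $u$ to $J(Q)^\perp$. Thus the dihedral angles of $Q$ are determined by the combinatorial type and the dihedral angles of $P$.

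{\bf Fact 3:} If $n\ge2$, then $S$ is irreducible.

{\bf Fact 4:} If $t$ is adjacent to $s$ with dihedral angle $\theta$, and $\hat t\in s^\perp$ is the corresponding normal of the polyhedron $F_s$, then $t=-s\cos\theta+\hat t\sin\theta$. Thus $\St(s)$ is determined up to isometry by $F_s$ and the dihedral angles of $P$ along the facets of $F_s$.

\begin{lemma}\label{twostars}
Let $n\ge4$, and let $s,t$ be adjacent. Then $\St(s)\cap\St(t)$ spans $\RR^{n,1}$, and $\St(s)\cup\St(t)$ is irreducible.
\end{lemma}
\begin{proof}
The intersection contains $s$, $t$, and every $u$ which cuts out a facet of the ridge $F_s\cap F_t$. By Fact 3 applied to the ridge, the projections of these vectors $u$ span $\{s,t\}^\perp$. This gives the first claim.

Suppose that $\St(s)\cup\St(t)$ is divided into two mutually orthogonal parts. They remain orthogonal after projection to $s^\perp$, because $s$ is orthogonal to the part which does not contain it. By Fact 3 applied to $F_s$, the set $\St(s)\setminus\{s\}$ lies in one part. The same is true of $\St(t)\setminus\{t\}$. These two sets have a common element $u$, and their union is $\St(s)\cup\St(t)$. So one of the parts is empty.
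\end{proof}

\begin{theorem}[Andreev \cite{Andreev}]\label{rigid}
Let $P,P'\subset\HH^d$ be acute-angled polyhedra of finite volume, where $d\ge3$. Any combinatorial equivalence between them which preserves dihedral angles is induced by an isometry.
\end{theorem}
\begin{proof}
For $d=3$, this is the uniqueness part of Andreev's theorem. We recall the induction for $d\ge4$. Write the equivalence as $s\mapsto s'$. By Fact 2 and the inductive hypothesis, it is induced by an isometry on each facet. By Fact 4, for each $s$ there is an isometry $g_s$ with $g_st=t'$ for all $t\in\St(s)$. If $s$ and $t$ are adjacent, then $g_s=g_t$ by Lemma \ref{twostars}. Since the adjacency graph is connected, all the $g_s$ are equal.
\end{proof}

From here on, $n\ge4$ and $P\subset\HH^n$ is a Coxeter polyhedron. A ridge $R$ with dihedral angle $\pi/m$ has {\it label} $m=m_R$. The constants $C_1,C_2,\dots$ depend only on $n$.

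\section{Packing bounds}

The purpose of this section is to show that the adjacency graph of $P$ is sparse, and that few graphs occur.

\begin{lemma}\label{packing}
For every $b>0$ there is a number $K(n,b)$ such that, for any $p\in\HH^n$, at most $K(n,b)$ normals $s\in S$ satisfy $0\le-\ip ps\le b$.
\end{lemma}
\begin{proof}
Write such a normal as $s=b_sp+v_s$, where $0\le b_s\le b$ and $v_s$ lies in the Euclidean space $p^\perp$. Then $|v_s|^2=1+b_s^2$. For $s\ne t$, Fact 1 gives $\ip{v_s}{v_t}\le b_sb_t$. So the cosine of the angle between $v_s$ and $v_t$ is at most $b^2/(1+b^2)<1$, and the lemma follows from the compactness of the sphere.
\end{proof}

We put $\kappa=K(n,2)$.

\begin{lemma}\label{farthest}
Every nonempty $A\subset S$ has an element $s$ such that at most $\kappa$ elements $t\in A$ satisfy $\ip st\ge-1$.
\end{lemma}
\begin{proof}
Fix $x$ in the interior of $P$, and put $a_t=-\ip xt>0$. Choose $s\in A$ with $a_s$ as large as possible. The projection of $x$ to the wall $s^\perp$ is the point
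$$p=\frac{x+a_ss}{\sqrt{1+a_s^2}}\in\HH^n.$$
We have $\ip ps=0$. If $t\in A$ and $-1\le\ip st\le0$, then
$$0\le-\ip pt=\frac{a_t-a_s\ip st}{\sqrt{1+a_s^2}}\le\frac{2a_s}{\sqrt{1+a_s^2}}\le2.$$
Now apply Lemma \ref{packing}.
\end{proof}

\begin{cor}\label{sparse}
Any $A\subset S$ contains at most $\kappa|A|$ adjacent pairs and at most $2^\kappa|A|$ cliques. For $2\le j\le n$, the total volume of the $j$-dimensional faces of $P$ is at most $C_1N$.
\end{cor}
\begin{proof}
Remove the elements of $A$ one at a time, always choosing the one given by Lemma \ref{farthest}. When $s$ is removed, at most $\kappa$ elements of $\St(s)$ are still present. Assigning each clique to the first of its elements to be removed, we obtain both counts.

By Fact 2, $P$ therefore has at most $2^\kappa N$ edges. Each edge lies in at most $2(n-1)!$ flags which begin with a vertex and end with a $j$-face. These flags index the simplices in the barycentric subdivisions of the $j$-faces, taken in the Klein model. The volume of a hyperbolic $j$-simplex, possibly with ideal vertices, is bounded in terms of $j$.
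\end{proof}

The next result is needed only for Theorem \ref{growth}. It combines the separator theorem for balls with a standard way of counting graphs with small separators (compare \cite{BBK}).

\begin{theorem}\label{graphs}
Up to isomorphism, at most $C_2^N$ graphs on $N$ vertices occur as adjacency graphs of Coxeter polyhedra in $\HH^n$.
\end{theorem}
\begin{proof}
Let $g(N)$ be the number of isomorphism classes of graphs on $N$ vertices which are induced subgraphs of such adjacency graphs. Consider one of them, with vertex set $A\subset S$. To each $s\in A$ we associate the closed cap $\{\xi\in\partial\HH^n\mid\ip\xi s\ge0\}$. Adjacent normals have intersecting caps. If $\ip st<-1$, then $s+t$ is timelike and has negative product with the interior points of $P$, hence with every $\xi$, so the two caps are disjoint. By Lemma \ref{farthest}, no point lies in more than $\kappa$ caps. Choose any point of $\partial\HH^n$, set aside the caps containing it, and project the others stereographically to balls in $\RR^{n-1}$.

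The separator theorem \cite{MTTV} concerns at most $N$ balls in $\RR^d$ which cover no point more than $\kappa$ times. It gives a sphere which meets $O(\kappa^{1/d}N^{1-1/d})$ of the balls and has at most $\frac{d+1}{d+2}N$ of the remaining ones on each side. So there are $\alpha,c<1$ and $\beta$, depending only on $n$, with the following property. For large $N$, our graph is the union of two induced subgraphs with $N_1,N_2\le\alpha N$ vertices, which have at most $\beta N^c$ vertices in common. Counting the choices of $N_1,N_2$ and of the identification of the common vertices, we get
$$g(N)\le N^{2+2\beta N^c}\max g(N_1)g(N_2),$$
where the maximum is over $N_1,N_2\le\alpha N$ with $N\le N_1+N_2\le N+\beta N^c$.

Fix $\gamma$ with $c<\gamma<1$, and put $h(N)=N-N^\gamma$. Since $N_i^\gamma\ge N_i(\alpha N)^{\gamma-1}$, we have
$$h(N_1)+h(N_2)\le h(N)-(\alpha^{\gamma-1}-1)N^\gamma+\beta N^c.$$
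Hence there is $N_0$ such that for $N\ge N_0$ we have $N_1,N_2\ge2$ and
$$h(N_1)+h(N_2)+(2+2\beta N^c)\log N\le h(N).$$
Choose $B\ge1$ so that $\log g(N)\le Bh(N)$ for $2\le N<N_0$. By induction, this inequality holds for all $N\ge2$.
\end{proof}

\section{Small dihedral angles}

In this section, we show that ridges with large labels are rare. Let $\varphi(Q)$ denote the number of facets of a face $Q$.

\begin{lemma}\label{area}
There is $a>0$, depending only on $n$, such that $\Area(G)\ge a\,\varphi(G)$ for every $2$-face $G$ of $P$.
\end{lemma}
\begin{proof}
The angle of $G$ at an ideal vertex is $0$. At a finite vertex, it is determined by the Coxeter diagram of the finite stabilizer, which has $n$ nodes, together with the two nodes not in $J(G)$. If these nodes lie in different components, the angle is $\pi/2$. Otherwise it depends only on their component. Apart from the dihedral diagrams, which give the angles $\pi/m$, there are finitely many connected finite Coxeter diagrams with at most $n$ nodes. Thus the set of possible angles contains no infinite strictly increasing sequence. The same then holds for the sums of three or four such angles.

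A $q$-gon with angles $\theta_i$ has area $(q-2)\pi-\sum\theta_i>0$. By the above, this is bounded away from zero for $q=3,4$. For $q\ge5$ it is at least $(q-4)\pi/2\ge q\pi/10$.
\end{proof}

Let $R=F_s\cap F_t$ be a ridge with label $m\ge7$, and let $\Pi$ be the Euclidean plane spanned by $s$ and $t$. The unit vectors $w\in\Pi$ with $\ip ws\le0$ and $\ip wt\le0$ form an arc $\omega$ of length $\pi/m$. Note that $m/2\pi>1$. For a face $G$ of $R$, possibly $R$ itself, define the wedge
$$T(R,G)=\left\{z\cosh r+w\sinh r \;\middle|\; z\in G\cap\HH^n,\ w\in\omega,\ r\ge0,\ \cosh r\le\frac m{2\pi}\right\}.$$

\begin{lemma}\label{wedge}
If $u\in S$ cuts out a facet of $R$, then $u$ is orthogonal to $\Pi$. Moreover $T(R,R)\subset P$, and every $x\in T(R,R)$ satisfies $-\ip xs\le\frac12$ and $-\ip xt\le\frac12$.
\end{lemma}
\begin{proof}
Let $x=z\cosh r+w\sinh r\in T(R,R)$. Then
$$0\le-\ip xs\le\sinh r\,\sin\frac\pi m\le\frac12,$$
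and likewise for $t$. Let $u\in S\setminus\{s,t\}$. If $u$ is orthogonal to $\Pi$, then $\ip xu=\ip zu\cosh r\le0$.

Otherwise, write $u=u'+u''$ with $u'\in\Pi^\perp$ and $u''\in\Pi$, and put $\lambda=|u''|$. We have $|s+t|=2\sin(\pi/2m)\le\pi/m$. So by Fact 1,
$$\frac12\le-\ip u{s+t}=-\ip{u''}{s+t}\le\frac{\lambda\pi}m,$$
which gives $\lambda\ge m/2\pi$. Hence $\ip{u'}{u'}=1-\lambda^2<0$. In particular, the Gram matrix of $s,t,u$ is not positive definite. Since the facets of $R$ have positive dimension, Fact 2 shows that $u$ does not cut out one of them.

Also $\ip z{u'}=\ip zu\le0$, so the reverse Cauchy--Schwarz inequality gives $\ip z{u'}\le-\sqrt{\lambda^2-1}$. Therefore
$$\ip xu\le-\sqrt{\lambda^2-1}\,\cosh r+\lambda\sinh r.$$
The right side is nonpositive because $\cosh r\le\lambda$. Thus $x\in P$.
\end{proof}

\begin{theorem}\label{labels}
Summing over the ridges $R$ with $m_R\ge7$, we have
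$$\sum_R m_R^2\,\varphi(R)\le C_3N.$$
\end{theorem}
\begin{proof}
Let $R=F_s\cap F_t$ have label $m\ge7$, and let $G$ be a $2$-face of $R$ (so $G=R$ if $n=4$). By Fact 2, there is a $4$-face $Q$ of $P$ with $J(Q)=J(G)\setminus\{s,t\}$. Each element of $J(Q)$ cuts out a facet of $R$, so is orthogonal to $\Pi$. By Lemma \ref{wedge}, $T(R,G)\subset Q$. The metric on this wedge is $dr^2+\sinh^2r\,dw^2+\cosh^2r\,dz^2$, so
$$\Vol(T(R,G))=\frac{\pi}{3m}\left(\Big(\frac m{2\pi}\Big)^3-1\right)\Area(G)\ge c_0m^2\varphi(G),$$
where $c_0>0$ depends only on $n$, by Lemma \ref{area}.

For a fixed $Q$, the pair $(R,G)$ is determined by $\{s,t\}$. By Lemmas \ref{wedge} and \ref{packing}, a point of $Q$ therefore lies in at most $\kappa^2$ of the wedges assigned to $Q$. Summing over $Q$ and using Corollary \ref{sparse}, we obtain
$$c_0\sum_R m_R^2\sum_{G\subset R}\varphi(G)\le\kappa^2C_1N.$$

It remains to see that $\varphi(R)\le\sum_{G\subset R}\varphi(G)$. Given a facet $R\cap F_u$ of $R$, choose an edge $E$ in it. The face $G$ with $J(G)=J(E)\setminus\{u\}$ is a $2$-face of $R$ which has $E$ as a side, and the pair $(G,E)$ determines $u$.
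\end{proof}

\section{Small facets}

We now identify the facets to which rigidity will be applied, and show that they are the majority.

\begin{definition}
A facet $F_s$, or its normal $s$, is {\it $D$-small} if $\varphi(F_s)\le D$ and the following ridges of $P$ all have label at most $D$: those contained in $F_s$, and those which meet $F_s$ in a face of dimension $n-3$.
\end{definition}

\begin{lemma}\label{finitestars}
Fix $n$ and $D$. As $s$ ranges over the $D$-small normals of all Coxeter polyhedra in $\HH^n$, the sets $\St(s)$ fall into finitely many orbits of $\Isom(\HH^n)$.
\end{lemma}
\begin{proof}
The facet $F_s$ is an acute-angled polyhedron of dimension $n-1\ge3$ with at most $D$ facets, so there are finitely many possibilities for its combinatorial type. Its dihedral angle along a face $F_s\cap F_t\cap F_u$ is determined by the labels of $F_s\cap F_t$, $F_s\cap F_u$ and $F_t\cap F_u$, all of which are at most $D$. By Theorem \ref{rigid}, there are finitely many possibilities for $F_s$ up to isometry. The lemma now follows from Fact 4.
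\end{proof}

A single star need not be irreducible, since $s$ may be orthogonal to all its neighbors. For this reason we need small facets in adjacent pairs.

\begin{lemma}\label{most}
Let $D\ge6$. With at most $C_4N/D$ exceptions, every $s\in S$ is $D$-small and is adjacent to another $D$-small normal.
\end{lemma}
\begin{proof}
Let $H\subset S$ be the set of normals which are not $D$-small. By Corollary \ref{sparse}, at most $2\kappa N/D$ normals have more than $D$ neighbors. A ridge $R$ is one of the ridges in the above definition for $2+\varphi(R)\le2\varphi(R)$ facets. So by Theorem \ref{labels},
$$|H|\le\frac{2\kappa N}D+\frac{2C_3N}{D^2}.$$
Let $I$ be the set of $D$-small normals whose neighbors all lie in $H$. It suffices to prove that $|I|\le2^{\kappa+1}n|H|$.

Consider the $3$-faces $Q$ with $J(Q)\subset H$. Let $i(Q)$ and $h(Q)$ be the numbers of facets of $Q$ which are cut out by normals in $I$ and in $H$, respectively. For $s\in I$, choose a $2$-face $G$ of $F_s$. Then $J(G)\setminus\{s\}\subset H$, so $s$ cuts out a facet of one of these $3$-faces. Hence $|I|\le\sum_Qi(Q)$.

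If two facets of $Q$ share an edge, then the normals which cut them out are adjacent, by Fact 2. So each facet of $Q$ coming from $I$ borders at least three facets of $Q$, all coming from $H$. These incidences form a simple bipartite subgraph of the dual graph of $Q$, which is planar. By Euler's formula, $3i(Q)\le2(i(Q)+h(Q))$, that is, $i(Q)\le2h(Q)$.

Finally, a face $Q$ together with a facet of it coming from $H$ is determined by a clique of $n-2$ elements of $H$, one of which is marked. By Corollary \ref{sparse}, $\sum_Qh(Q)\le2^\kappa n|H|$.
\end{proof}

\section{Finiteness theorems for hyperbolic reflection groups}

We can now prove the results announced in the introduction. For a set $X$ of unit vectors, let $\Delta_X$ be the group generated by the reflections $r_s$ in the walls $s^\perp$, $s\in X$.

\begin{theorem}\label{main}
Let $n\ge4$ and $0<\epsilon<1$. There is a finite collection $\cL$ of finite irreducible sets of unit vectors in $\RR^{n,1}$ with the following property. For every Coxeter polyhedron in $\HH^n$, and for at least $(1-\epsilon)N$ of its $N$ normals $s$, there is a set $X$ with $\St(s)\subset X\subset S$ which is isometric to a member of $\cL$. In particular:
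\begin{enumerate}
\item the corresponding facets $F_s$ belong to a finite set of congruence classes which depends only on $n$ and $\epsilon$;
\item every reflection group in $\Isom(\HH^n)$ contains a conjugate of one of the groups $\Delta_X$, $X\in\cL$, and these groups are absolutely irreducible and Zariski dense.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $D\ge\max(6,C_4/\epsilon)$. By Lemma \ref{most}, at least $(1-\epsilon)N$ normals $s$ are $D$-small and have a $D$-small neighbor $t$. For such a pair, put $X=\St(s)\cup\St(t)$. This set is irreducible by Lemma \ref{twostars}.

By Lemma \ref{finitestars}, we may move $P$ by an isometry so that $\St(s)$ is one of finitely many model sets, and then $\St(t)$ is the image of a model set under an isometry $g$. By Lemma \ref{twostars}, $g$ sends some basis contained in the second model set into the first model set. There are finitely many such linear maps. So the sets $X$ fall into finitely many isometry classes, and we let $\cL$ consist of representatives of these classes.

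Statement (1) holds because $F_s$ is determined by $s$ and $\St(s)$. For (2), only the last assertion remains. Let $U$ be a nonzero $\Delta_X$-invariant subspace of the complexification of $\RR^{n,1}$. Since $X$ spans, some $v\in U$ and $s\in X$ have $\ip vs\ne0$, and then $v-r_sv=2\ip vs s$ shows that $s\in U$. For the same reason, $U$ contains every element of $X$ which is not orthogonal to $U$. As $X$ is irreducible, $U$ is the whole space. An irreducible subgroup of $\Isom(\HH^n)$ is Zariski dense \cite{BH04}.
\end{proof}

In what follows, $\cL$ is the collection obtained for $\epsilon=\frac12$. We say that $\G$ is {\it defined by a form $f$ over a field $K\subset\RR$} if $\G$ preserves a $K$-subspace $W$ with $W\otimes_K\RR=\RR^{n,1}$, on which the Lorentzian form restricts to a $K$-valued form $f$. The pair $(K,f)$ is {\it admissible} if $K$ is a totally real number field and $f^\sigma$ is definite for every non-identity embedding $\sigma:K\to\RR$. By \cite{Vinberg67}, a reflection group is quasi-arithmetic precisely when it is defined by an admissible pair. It is arithmetic when it is also commensurable with the stabilizer of a lattice in $W$ over the ring of integers $\cO_K$.

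\begin{cor}\label{forms}
There are finitely many pairs $(k_i,f_i)$, each consisting of a subfield of $\RR$ and a quadratic form over it, with the following property. If a reflection group in some dimension $n\ge4$ is defined by a form $f$ over $K$, then for some $i$ we have $k_i\subset K$, and $f$ is similar to $f_i$ over $K$. If $(K,f)$ is admissible, then $K=k_i$.

Thus the quasi-arithmetic reflection groups in dimensions $n\ge4$ have finitely many fields of definition, and are defined by finitely many similarity classes of forms.
\end{cor}
\begin{proof}
By \cite{Prokhorov86, Khovanskii86}, we may fix $n$. Let $X\in\cL$. Since $X$ is irreducible, it contains a basis $s_0,\dots,s_n$ in which each $s_j$ with $j\ge1$ is not orthogonal to some earlier vector $s_{l(j)}$. Indeed, if the vectors chosen so far span a proper subspace, then some element of $X$ lies neither in this subspace nor in its orthogonal complement. Put
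$$v_0=s_0,\qquad v_j=v_{l(j)}-r_{s_j}v_{l(j)}.$$
Then $v_j$ is a nonzero multiple of $s_j$. Let $f_X$ be the form with matrix $(\ip{v_i}{v_j})$, and let $k_X$ be the field generated by the entries of this matrix. These are the required pairs.

To see this, let $\G$ be defined by $f$ over $K$, with $K$-structure $W$. By Theorem \ref{main}, we may assume that $\G\supset\Delta_X$ for some $X\in\cL$. The $(-1)$-eigenspace of $r_{s_0}$ in $W$ contains a nonzero vector $\lambda s_0$, and $\lambda^2\in K$. By induction, $\lambda v_j\in W$ for every $j$. These vectors form a basis of $W$ in which $f=\lambda^2f_X$. So $k_X\subset K$, and the forms are similar.

Suppose that $(K,f)$ is admissible. There are $[K:k_X]$ embeddings $\sigma:K\to\RR$ which are the identity on $k_X$. For each of them, $f^\sigma=\sigma(\lambda^2)f_X$ is indefinite, so $\sigma$ is the identity. Hence $K=k_X$.
\end{proof}

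\begin{cor}[\cite{ABSW, Nikulin07}]\label{arithmetic}
There are finitely many conjugacy classes of maximal arithmetic reflection groups in dimensions $n\ge4$.
\end{cor}
\begin{proof}
Fix $n$ and $X\in\cL$, and let $\G\supset\Delta_X$ be an arithmetic reflection group. By the preceding proof, its field of definition is $k=k_X$, and it preserves the $k$-span $W_X$ of $v_0,\dots,v_n$. Let $A_X\subset A_\G$ be the $\cO_k$-spans of $\Delta_X$ and of $\G$ in $\End_k(W_X)$. Every element of $\G$ has a power which preserves a lattice, so its trace lies in $\cO_k$. Therefore
$$A_X\subset A_\G\subset A_X^\#=\{g\in\End_k(W_X)\mid\tr(gA_X)\subset\cO_k\}.$$
Since $\Delta_X$ is absolutely irreducible, $A_X$ contains a $k$-basis of $\End_k(W_X)$, by Burnside's theorem. So $A_X^\#$ is a lattice containing $A_X$ with finite index, and there are finitely many possibilities for the ring $A_\G$.

The reflections of $\HH^n$ which lie in $A_\G$ generate a group $\G'\supset\G$ which preserves the lattice $A_\G v_0$. By admissibility, $\G'$ is discrete. If $\G$ is a maximal reflection group, then $\G=\G'$, so $\G$ is determined by $A_\G$.
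\end{proof}

Our last application again concerns all reflection groups.

\begin{theorem}\label{growth}
For $n\ge4$ there is a constant $C=C(n)$ such that the following hold.
\begin{enumerate}
\item A Coxeter polyhedron $P\subset\HH^n$ with $N$ facets satisfies $N/C\le\Vol(P)\le CN$.
\item Up to isometry, at most $C^N$ Coxeter polyhedra in $\HH^n$ have $N$ facets.
\item Up to conjugacy, at most $C^V$ reflection groups in $\Isom(\HH^n)$ have covolume at most $V$.
\end{enumerate}
\end{theorem}
\begin{proof}
The upper bound in (1) is part of Corollary \ref{sparse}. For the lower bound, let $X\subset S$ be isometric to a member of $\cL$. Its Gram matrix is $\mathrm{Id}-M$, where $M$ is nonnegative and indecomposable. The Gram matrix has a negative eigenvalue, since $X$ spans $\RR^{n,1}$. By the Perron--Frobenius theorem, $M$ has a positive eigenvector $(c_u)_{u\in X}$ with eigenvalue $\mu>1$. Put $x=\sum c_uu$. Then
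$$\ip xu=(1-\mu)c_u<0\qquad(u\in X),$$
so $x$ is timelike. It has negative product with the interior points of $P$, so we may scale the $c_u$ by a positive number to get $x\in\HH^n$. A normal $t\in S\setminus X$ is not orthogonal to all of $X$, so by Fact 1,
$$\ip xt\le-\tfrac12\min_{u\in X} c_u.$$
The numbers $\mu$ and $c_u$ depend only on the member of $\cL$. Hence there are $\delta,\rho>0$, depending only on $n$, such that the ball of radius $\delta$ about $x$ lies in $P$, and each of its points is within distance $\rho$ of every wall $u^\perp$ with $u\in X$.

By Theorem \ref{main}, we can thus assign to each of at least $N/2$ normals $s$ a ball of radius $\delta$ in $P$ lying within distance $\rho$ of $s^\perp$. By Lemma \ref{packing}, no point lies in the balls of more than $K(n,\sinh\rho)$ normals. This proves (1).

The adjacency graph of $P$ and the labels of its ridges give a presentation of $\G$. By Mostow--Prasad rigidity \cite{Prasad73}, they determine $\G$ up to conjugacy, and hence $P$ up to isometry. By Theorem \ref{graphs}, there are at most $C_2^N$ choices for the graph. By Corollary \ref{sparse} and Theorem \ref{labels}, the sum of all the labels is at most $L=(6\kappa+C_3)N$. There are at most $2^L$ sequences of positive integers of a given length with sum at most $L$. This proves (2), and (3) follows from (1) and (2) after increasing $C$.
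\end{proof}

\section{Conclusion}

Theorem \ref{main} leaves a small proportion of the facets uncontrolled, and some exceptions are unavoidable, since repeated doubling produces arbitrarily large facets. Doubling, however, does not enlarge the field generated by the entries of the Gram matrix. This suggests the following stronger statement.

\begin{conjecture}
There is a number field which contains the entries of the Gram matrices of all Coxeter polyhedra in all dimensions $n\ge4$.
\end{conjecture}

The conjecture would imply a uniform bound on the labels of ridges. For quasi-arithmetic polyhedra such a bound follows from Corollary \ref{forms}, because $\cos^2(\pi/m)$ lies in the field of definition. In general, Theorem \ref{labels} gives only $m\le\sqrt{C_3N}$. The obstacle is that the irreducible sets of Theorem \ref{main} are rigid individually, while their relative positions may be determined by the large facets between them.

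In dimension $3$ the facets are polygons, which are not rigid, and our argument does not apply. We do not know whether infinitely many fields define quasi-arithmetic reflection groups in $\HH^3$. By Corollary \ref{forms} and \cite{DottiKolpakov}, every other dimension is now settled.

Finally, it would be interesting to find a short list of irreducible sets, one of which must occur in every Coxeter polyhedron of a given dimension. Such a list would contain the information needed to enumerate the fields and forms of all arithmetic and quasi-arithmetic reflection groups in that dimension. The value of $D$ which comes from our proof is far too large for this, and a practical bound would need the finer local estimates developed for the dimension problem in \cite{GuoZheng, Kolpakov}.

\end{document}
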